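\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\def\R{\mathbb{R}}
\def\CP{\mathbb{CP}}
\def\t{\mathfrak{t}}
\def\cL{\mathcal{L}}
\def\cK{\mathcal{K}}
\def\eps{\varepsilon}
\def\la{\langle}
\def\ra{\rangle}

\title[Hard Lefschetz for torus actions]{The hard Lefschetz property for Hamiltonian torus actions and their reductions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a compact Hamiltonian $T$-manifold with isolated fixed points. Karshon asked whether $M$ has the hard Lefschetz property, and Tolman asked whether its even Betti numbers are unimodal. We answer both questions positively, in every dimension, for actions of complexity at most two and, more generally, whenever no four weights at a fixed point are proportional. In fact $M$ and all its regular reductions satisfy the Hodge--Riemann relations, because these relations propagate from the one-skeleton. We also prove the relations for multiplicity-free Hamiltonian manifolds and for circle actions with index-increasing moment map.
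\end{abstract}
\maketitle

\section{Introduction}

Let $(M,\omega)$ be a compact connected symplectic manifold on which a torus $T$ acts with moment map $\Phi:M\to\t^*$. A \emph{regular reduction} of $M$ is its symplectic reduction by a subtorus at a regular value. We allow the trivial subtorus, so $M$ is one of its own regular reductions. A \emph{stratum} is a component of the fixed set of a subtorus, and its \emph{rank} is the dimension of its moment image. The strata of rank at most one form the \emph{one-skeleton}.

We call a compact symplectic orbifold $(X,\omega)$ of dimension $2d$ \emph{Hodge--Riemann}, or HR, if for $0\le k\le d/2$ the form
$$\alpha\mapsto(-1)^k\int_X\alpha^2\omega^{d-2k}$$
is positive definite on the kernel of $\omega^{d-2k+1}$ in $H^{2k}(X)$.\footnote{Cohomology has real coefficients. A disconnected orbifold is HR if its components are.} This implies that $\omega^{d-2k}:H^{2k}(X)\to H^{2d-2k}(X)$ is bijective. When the odd cohomology vanishes this is the \emph{hard Lefschetz property}, and it makes the sequence $b_0,b_2,\dots,b_{2d}$ unimodal.

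Suppose that the fixed points of $M$ are isolated. Karshon asked whether $M$ has the hard Lefschetz property, and Tolman asked whether its even Betti numbers are unimodal \cite{JHKLM}. The questions were posed for circles, but a generic circle in $T$ has the same fixed points as $T$. Hodge theory does not settle them: there need not be an invariant K\"ahler structure, even for actions of complexity one \cite{To} or for multiplicity-free actions \cite{Wo}.

The hard Lefschetz property is known in dimension four \cite{Ka}, for semifree actions \cite{Ch1}, for moment maps that are constant on the fixed points of each index \cite{CK2}, and for six-dimensional index-increasing GKM manifolds \cite{CK3}. Unimodality is known in dimensions eight \cite{CK1} and ten \cite{Ch3}, and for index-increasing moment maps \cite{Ch2}. The toric case is classical, and we use it.

\begin{theorem}[see McMullen \cite{Mc}]\label{th:toric}
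Compact symplectic toric orbifolds are HR.
\end{theorem}

We also use the following consequences of equivariant Morse theory. For orbifolds see \cite{LT}.

\begin{theorem}[Kirwan \cite{Ki1}]\label{th:kirwan}
For a Hamiltonian torus action on a compact orbifold, the equivariant cohomology is a free module over that of a point. It injects into the equivariant cohomology of the fixed set, and surjects onto the cohomology of each regular reduction. For a circle action, ordinary cohomology surjects onto that of an extremal fixed component.
\end{theorem}

Tolman and Weitsman \cite{TW} described the cohomology of the reduction at $\mu$ in terms of the half-spaces whose boundary contains $\mu$. Goldin and Mare \cite{GM} made this explicit for coadjoint orbits. They used bases that are triangular for a height function, and found that only the directions of the walls matter. Half-spaces and walls also appear in our study of positivity. We show that the HR property at $\mu$ is forced by the HR property on the walls and on one side of a hyperplane through $\mu$. Our main result is:

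\begin{theorem}\label{th:main}
Suppose that the fixed points of $M$ are isolated, and that at each of them every line through the origin of $\t^*$ contains at most three weights, counted with multiplicity. Then $M$ and all its regular reductions are HR. In particular, they have the hard Lefschetz property and unimodal even Betti numbers.
\end{theorem}

\begin{corollary}\label{cor}
These conclusions hold in each of the following cases.
\begin{enumerate}
\item[(a)] $T$ acts effectively with isolated fixed points, and the complexity $\frac12\dim M-\dim T$ is at most two.
\item[(b)] $T$ is a maximal torus of a compact connected group whose Hamiltonian action on $M$ is multiplicity-free, that is, whose nonempty reduced spaces are points.
\end{enumerate}
\end{corollary}

Theorem~\ref{th:main} comes from a statement which does not need isolated fixed points. We call a stratum of rank one \emph{good} if its reductions at all interior values are HR, where the singular ones are desingularized as in Section~\ref{s:two}.

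\begin{theorem}\label{th:skeleton}
If the fixed components of $M$ are HR and its strata of rank one are good, then all regular reductions of $M$ are HR.
\end{theorem}

For circle actions, a dimension count with a triangular basis strengthens the theorems of \cite{CK2} and \cite{Ch2}.

\begin{theorem}\label{th:index}
Let $T=S^1$ act with isolated fixed points. Suppose that $\Phi(p)<\Phi(q)$ whenever the fixed point $p$ has smaller Morse index than the fixed point $q$. Then $M$ is HR.
\end{theorem}

\noindent{\bf Remarks.}

\noindent 1. We do not answer the questions of Karshon and Tolman for arbitrary circle actions. Theorem~\ref{th:skeleton} shows that a counterexample must have a stratum of rank one which is not good, and such a stratum has dimension at least eight.

\noindent 2. Some hypothesis on the fixed set is needed, since the hard Lefschetz property need not survive reduction \cite{Li1}.

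\noindent 3. Several ideas below come from elsewhere. Following the relations through wall crossings is McMullen's strategy \cite{Mc}. The concavity in Lemma~\ref{l:convex} is a form of Griffiths' positivity of Hodge bundles. Lemma~\ref{l:glue} is modelled on the theorem on polarized Hodge--Lefschetz complexes in \cite{GN}. Lemmas~\ref{l:bundle} and~\ref{l:blowup} are familiar rescaling arguments. The use of signs in the localization formula goes back to \cite{CK1,Ch2}, and the use of $b^+=1$ for four-dimensional reductions to \cite{Li2}.

\section{The Hodge--Riemann relations}

The HR condition makes sense for any class $\omega\in H^2(X)$ on a compact oriented orbifold of dimension $2d$, and it is an open condition. Put
$$F_k=\bigoplus_{j\le k}H^{2j}(X),\qquad B(u,v)=\int_Xuv\,e^{\omega},\qquad E_k=F_k\cap F_{k-1}^{\perp},$$
where orthogonality refers to $B$.

\begin{lemma}\label{l:B}
The class $\omega$ is HR if and only if, for every $k\geq0$, the form $B$ is nondegenerate on $F_k$ and $(-1)^kB$ is positive definite on $E_k$.
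\end{lemma}

\begin{proof}
A class in $H^{2k}$ killed by $\omega^{d-2k}$ is orthogonal to $F_k$. So either condition implies hard Lefschetz in even degrees. The even cohomology is then an orthogonal sum of strings $\alpha,\omega\alpha,\dots,\omega^m\alpha$, where $\alpha$ is primitive of degree $2a$, $m=d-2a$, and $c=\int\alpha^2\omega^m\ne0$.

The Gram matrix of a string is $c/(m-i-j)!$, read as zero if $i+j>m$. Now $(m-i)!/(m-i-j)!$ is a monic polynomial of degree $j$ in $m-i$. Vandermonde's formula therefore gives, for $l\le m$,
$$\det\Big(\frac1{(m-i-j)!}\Big)_{0\le i,j\le l}=(-1)^{l(l+1)/2}\prod_{i=0}^l\frac{i!}{(m-i)!}.$$
Thus the Gram--Schmidt vector with leading term $\omega^l\alpha$ has square of the same sign as $(-1)^lc$. Both conditions say that $(-1)^ac>0$ for every string.
\end{proof}

It follows that a product of HR spaces is HR if one factor has no odd cohomology, since $B$ is then a tensor product.

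\begin{lemma}\label{l:convex}
Each connected component of the set $U\subset H^2(X)$ of HR classes is convex.
\end{lemma}

\begin{proof}
Let $D_k(\omega)$ be the absolute value of the determinant of $B$ on $F_k$, in a fixed basis. Take $\omega\in U$ and $e\in H^2(X)$, and let $P$ be the orthogonal projection onto $F_k$. Differentiating $B(u,v)$ in the direction $e$ gives $B(eu,v)$. Hence
$$\frac{d^2}{dt^2}\Big|_{t=0}\log D_k(\omega+te)=\operatorname{tr}(Pe^2P)-\operatorname{tr}(PePeP)=\operatorname{tr}\big(Pe(1-P)eP\big).$$
The operator $(1-P)e$ kills $F_{k-1}$ and sends $E_k$ to $E_{k+1}$. The form $B$ is definite on these two spaces, with opposite signs, so the trace is at most zero. Therefore $D=\prod_{k=0}^dD_k$ is log-concave on every segment in $U$.

By Lemma~\ref{l:B}, $U$ is a union of components of $\{D\neq0\}$. Let $c(s)$, $0\le s\le1$, be a path in $U$. The set of $s$ with $[c(0),c(s)]\subset U$ is open. It is also closed, because on all these segments $D$ is at least $\min_s D(c(s))>0$. So it contains $s=1$.
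\end{proof}

\section{Cutting and gluing}

A function $\ell$ on an open subset of a compact symplectic orbifold $X$ is \emph{periodic} if its Hamiltonian flow is a circle action. We set $\ell=+\infty$ outside its domain, and we only consider levels near which the sublevel sets are compact. For a regular value $c$, the symplectic cuts $X_{\ell\le c}$ and $X_{\ell\ge c}$ contain the reduced space $X_{\ell=c}$, with opposite normal bundles \cite{Le}.

One can cut by several commuting periodic functions, and reduce at the same time. The data are \emph{regular} if at each point the constraints that hold with equality have independent differentials. Over a convex set of regular values the resulting orbifolds form a trivial family, and their symplectic class is an affine function of the values, by the Duistermaat--Heckman theorem. We refer to \cite{Le,LT,Me} for these constructions and for equivariant tubular neighbourhoods. We also use that moment maps have convex image and connected fibres, and that a local extremum of a component is a global one.

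\begin{lemma}\label{l:glue}
If $X_-=X_{\ell\le c}$, $X_+=X_{\ell\ge c}$ and $D=X_{\ell=c}$ are HR, then so is $X$.
\end{lemma}

\begin{proof}
Let $A=H^*(X_-)\oplus H^*(X_+)$ and define
$$\rho(u_-,u_+)=u_-|_D-u_+|_D,\qquad \gamma(b)=(i_{-*}b,-i_{+*}b),$$
where $i_\pm:D\to X_\pm$ are the inclusions. These maps are adjoint, and $\rho\gamma=0$. By Theorem~\ref{th:kirwan} for $X_-$, the map $\rho$ is onto. So $\gamma$ is injective and $H^*(X_-\cup_DX_+)=\ker\rho$.

The collapsing map $p:X\to X_-\cup_DX_+$ has circle fibres over $D$. This gives an exact sequence
$$H^{j-2}(D)\to(\ker\rho)^j\xrightarrow{p^*}H^j(X)\to H^{j-1}(D)\to(\ker\rho)^{j+1}.$$
The class $p^*\gamma(b)$ is represented by a multiple of $d(f\theta\wedge b)$, where $\theta$ is a connection form and $f$ is a cutoff function near $\ell=c$. It is therefore zero. By counting dimensions we get $H^*(X)=\ker\rho/\operatorname{im}\gamma$. This identification respects integrals and symplectic classes.

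We now use the spaces $F_k,E_k\subset A$ of Lemma~\ref{l:B}. Represent a nonzero $\alpha\in H^{2k}(X)$ by an element of $\ker\rho$, and let $u\in E_k$ have this element as its leading term. Let $E'\subset E_k$ consist of the elements whose leading term is in $\operatorname{im}\gamma$. Since $B$ is definite on $E_k$, we may subtract from $u$ its projection to $E'$. Its leading term still represents $\alpha$, and $u$ is now orthogonal to
$$F_{k-1}+E'\supset\gamma(F_{k-1}(D)).$$
Hence $\rho(u)$ lies in $F_{k-1}(D)$ and is orthogonal to $F_{k-1}(D)$. Since $D$ is HR, $\rho(u)=0$.

Thus $u$ defines a class on $X$ with leading term $\alpha$, which is orthogonal to $F_{k-1}(X)$ and has $(-1)^kB(u,u)>0$. By induction on $k$, the condition of Lemma~\ref{l:B} holds for $X$.
\end{proof}

\begin{lemma}\label{l:bundle}
Let $(Y,\omega_Y)$ be HR. Let $X_a\to Y$, $1\le a\le m$, be orbibundles with toric fibres, such that $H^*(X_a)$ surjects onto the cohomology of the fibre. Let $h_a\in H^2(X_a)$ restrict to the symplectic class of the fibre. Then $\omega_Y+\sum t_ah_a$ is HR on the fibre product for all sufficiently small $t_1,\dots,t_m>0$. The bound is uniform for classes near $\omega_Y$.
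\end{lemma}

\begin{proof}
Choose a homogeneous basis of $H^*(X_a)$ over $H^*(Y)$, and multiply its elements of degree $2j$ by $t_a^j$. Divide the integral by $\prod t_a^{d_a}$, where $2d_a$ is the dimension of the fibre. In the new bases the product, the integral and the given class are polynomial in $t$. At $t=0$ they are those of the Cartesian product of $Y$ with the fibres. This is HR by Theorem~\ref{th:toric}, and the condition is open.
\end{proof}

\begin{lemma}\label{l:blowup}
Let a periodic function $\ell$ attain its minimum $\ell_0$ on $F\subset X$. If $X$ and $F$ are HR, then so is $X_{\ell\ge\ell_0+t}$ for small $t>0$.
\end{lemma}

\begin{proof}
The components of $F$ contribute independently, so suppose that $F$ is connected, of codimension $2c>0$. The cut is a weighted blow-up along $F$. Its class is $\omega+te$, where $e$ is a negative multiple of the exceptional divisor, and its cohomology is
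$$H^*(X)\oplus\bigoplus_{j=1}^{c-1}e^jH^*(F).$$
The first summand is orthogonal to the others for the Poincar\'e pairing. Put $f_j(a)=t^{j-c/2}e^ja$ for $a\in H^*(F)$, and use $H^*(X)$ and the $f_j(a)$ with $j<c$ as coordinates.

Multiplication by $te$ sends $f_j(a)$ to $f_{j+1}(a)$, and sends $u\in H^*(X)$ to $t^{c/2}f_1(u|_F)$. The coordinates of this last class and of $f_c(a)$ tend to zero with $t$. The integral of $f_i(a)f_j(a')$ vanishes for $i+j<c$, tends to zero for $i+j>c$, and is a fixed negative multiple of $\int_Faa'$ for $i+j=c$.

The limit is therefore the orthogonal sum of $H^*(X)$ and $H^*(F\times\CP^{c-2})$, where the second summand has its degrees raised by two and its pairing negated. It is absent if $c=1$. This limit satisfies the HR relations.
\end{proof}

\begin{lemma}\label{l:slab}
Let $\ell$ be periodic on all of $X$, with no critical values other than its minimum and maximum. If the two extremal sets and all the reductions in between are HR, then so is $X$.
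\end{lemma}

\begin{proof}
Cut $X$ down to a short interval with a given endpoint $c$. The result is a bundle of weighted projective spaces over the reduced space or the extremal set at $c$. By Lemma~\ref{l:bundle} it is HR if the interval is short enough. By compactness, $\ell(X)$ has a finite partition into such intervals. Apply Lemma~\ref{l:glue} repeatedly.
\end{proof}

Now let $Y$ be HR and let $\nu_1,\dots,\nu_m$ be Hermitian orbibundles over $Y$. Give a neighbourhood of $Y$ in $\bigoplus\nu_a$ the minimal coupling form. Let $y_a\ge0$ be the Hamiltonian of a fibrewise circle action with positive weights on $\nu_a$.

Consider a polytope $\Delta\subset\R_{\ge0}^m$ with rational normals, and discard the $\nu_a$ for which $y_a$ vanishes on $\Delta$. We call $\Delta$ \emph{regular} if it is cut out of its affine span by inequalities, including the $y_a\geq0$, such that those which are equalities at any one point are independent. Faces of regular polytopes are regular. Reducing and cutting $y^{-1}(\Delta)$ gives an orbifold $Y(\Delta)$.

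\begin{lemma}\label{l:polytope}
There is $R>0$ such that $Y(\Delta)$ is HR for every regular $\Delta\subset[0,R]^m$. The bound is uniform for symplectic forms near $\omega_Y$.
\end{lemma}

\begin{proof}
If $\Delta$ is a point, then $Y(\Delta)$ is a fibre product of weighted projective bundles, and Lemma~\ref{l:bundle} provides $R$. We keep this $R$ and argue by induction on $\dim\Delta$.

Suppose that $y_a=0$ is a facet. For small $t$, Lemma~\ref{l:slab} and the induction hypothesis apply to $\Delta\cap\{y_a\le t\}$. By Lemma~\ref{l:glue} we may remove this collar. So we can assume that all $y_a$ are positive on $\Delta$.

Take $p$ in the relative interior of $\Delta$ and put $\Delta_s=p+s(\Delta-p)$. Then $Y(\Delta_s)$ is a toric bundle over $Y(\{p\})$, and it is HR for small $s$ by Lemma~\ref{l:bundle}. The polytopes $\Delta_s$ are simple and have the same normal fan. We can therefore pass from $\Delta_s$ to $\Delta$ in finitely many steps, each of which moves one facet outwards without changing the fan. Each step adds a slab, to which Lemma~\ref{l:slab} applies by induction. Lemma~\ref{l:glue} finishes the proof.
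\end{proof}

\section{Actions of a two-dimensional torus}\label{s:two}

We begin with definitions for a connected Hamiltonian orbifold $M$ of any rank $r$. Divide the torus by the generic stabilizer. A \emph{wall} is a stratum $N$ of rank $r-1$. Let $\eta_N$ generate the circle which fixes $N$, and split the normal bundle of $N$ into its parts of positive and negative weight. In a tubular neighbourhood, rotating each part separately gives periodic functions $y_\pm\ge0$ with
$$\la\Phi,\eta_N\ra=\text{const}+y_+-y_-.$$
We call $\ell_N=y_++y_-$ a \emph{wall function}.

A value $\xi$ in the interior of $\Phi(M)$ is \emph{almost regular} if $\Phi^{-1}(\xi)$ meets no stratum of rank less than $r-1$. For each wall meeting this level, cut at $\ell_N\ge\delta_N$, and then reduce at $\xi$. For small $\delta_N>0$ these data are regular, since $y_+=y_->0$ on the cut. The result is a weighted form of Kirwan's desingularization \cite{Ki2}. We say that $\xi$ is \emph{good} if the result is HR for all sufficiently small $\delta_N>0$. This does not depend on the tubular neighbourhoods, which are unique up to isotopy. A regular value is good exactly when its reduction is HR. We say that $M$ is \emph{good} if all its almost regular values are.

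This section is devoted to the following theorem.

\begin{theorem}\label{th:two}
Let $M$ be a compact connected Hamiltonian orbifold of rank two. If its fixed components are HR and its walls are good, then $M$ is good.
\end{theorem}

Fix a point of $\Phi(M)$ and translate it to $0$. From now on $C$ runs over the fixed components in $\Phi^{-1}(0)$, and $N$ over the walls meeting $\Phi^{-1}(0)$. In a tubular neighbourhood of $C$ we have
$$\Phi=\sum_a y_a\chi_a,$$
where the $\chi_a$ are the distinct normal weights and $y_a\ge0$ generates the rotation of the corresponding subbundle. A \emph{vertex function} at $C$ is a linear form in the $y_a$ with positive rational coefficients.

We choose the neighbourhoods of the walls so that, near each $C\subset N$,
\begin{equation}\label{eq:compatible}
y_\pm=\sum_a\la\chi_a,\eta_N\ra_\pm\,y_a,\qquad\text{where } x_\pm=\max(\pm x,0).
\end{equation}
To do so, take the metric, the connection and the embedding of the normal bundle of $N$ to agree near $C$ with those of the model at $C$. The two symplectic forms then agree there, and Moser's isotopy is the identity there. Distinct walls meet only in fixed components. Hence, after shrinking the neighbourhoods, all wall and vertex functions commute near $\Phi^{-1}(0)$.

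Let $\cL$ consist of the $\ell_N$ and of finitely many vertex functions. For $\delta\in\R^{\cL}$, let $X(\xi,\delta)$ be obtained by cutting at $\ell\ge\delta_\ell$ for all $\ell\in\cL$ and reducing at $\xi$. A negative $\delta_\ell$ means that no cut is made. Inequalities between vectors are understood componentwise.

\begin{lemma}\label{l:monotone}
Under the hypotheses of Theorem~\ref{th:two}, there is $\eps>0$ with the following properties. Let $(\xi,\delta)$ be regular, with $|\xi|<\eps$ and $\delta<\eps$, and put $X=X(\xi,\delta)$.
\begin{enumerate}
\item[(a)] If $\ell\in\cL$ and $c<\eps$ is a regular value of $\ell$ on $X$, then $X_{\ell\le c}$, $X_{\ell=c}$ and the minimum set of $\ell$ on $X_{\ell\le c}$ are HR.
\item[(b)] If $\delta\le\delta'<\eps$ and $X(\xi,\delta')$ is regular and HR, then $X$ is HR.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $W$ be one of the three spaces. Suppose that $\ell$ is a vertex function, or that $\ell=\ell_N$ and $0$ is an endpoint of $\Phi(N)$. Then $\{\ell\le\eps,\ |\Phi|\le\eps\}$ shrinks to a fixed component $C$ as $\eps\to0$. So $W=C(\Delta)$ for a small regular polytope $\Delta$, and Lemma~\ref{l:polytope} applies.

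Now let $\ell=\ell_N$, with $0$ interior to $\Phi(N)$. Let $\beta$ generate a circle complementary to that of $\eta_N$. Near each $C\subset N$ put
$$g=\sum_{\la\chi_a,\eta_N\ra=0}|\la\chi_a,\beta\ra|\,y_a .$$
On $N$ this is the wall function of $C$. Since $N$ is good, we can fix a small $\sigma>0$ such that the reduction $Y$ of $N_{g\ge\sigma}$ at $0$ is HR.

Take $\eps$ much smaller than $\sigma$. By \eqref{eq:compatible}, no cut other than the one by $\ell_N$ meets the part of $W$ where $g\ge\sigma/2$. Where $g=\sigma$, the terms of $g$ with $\la\chi_a,\beta\ra>0$ and those with $\la\chi_a,\beta\ra<0$ each sum to nearly $\sigma/2$. So $\sigma$ is a regular value of $g$ on $W$. The spaces $W_{g\le\sigma}$ and $W_{g=\sigma}$ are disjoint unions of spaces $C(\Delta)$ with $\Delta$ small, and hence are HR.

To describe $W_{g\geq\sigma}$, first cut the neighbourhood of $N$ at $g\ge\sigma$, and reduce by the circle of $\beta$ at $\la\xi,\beta\ra$. This gives a neighbourhood of $Y$, where the form on $Y$ is close to the original one. The functions $y_\pm$ descend to it and rotate the two parts of the normal bundle of $Y$. By the tubular neighbourhood theorem, $W_{g\ge\sigma}=Y(\Delta)$ for a segment or point $\Delta$ in the square $0\le y_\pm\le\eps$. It is HR by Lemma~\ref{l:polytope}. So $W$ is HR by Lemma~\ref{l:glue}.

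(b) Impose the cuts $\ell\ge\delta'_\ell$ on $X$ one at a time. After a slight generic increase of $\delta'$, each cut is at a regular value and the last space is still HR. By (a) and Lemma~\ref{l:glue}, we can undo the cuts in reverse order.
\end{proof}

Suppose now that $0$ is interior to $\Phi(M)$. Then the weights at each $C$ span the plane positively. Put
$$\Delta_C(\xi)=\Big\{y\ge0:\sum y_a\chi_a=\xi\Big\}.$$
Let $\Delta_C(\xi,\delta)$ be the part of this polyhedron where $\ell\ge\delta_\ell$ for all $\ell\in\cL$ defined near $C$.

For small $\xi$ let $m_\ell(\xi)$ be the minimum of $\ell$ on $\Phi^{-1}(\xi)$. It is $|\la\xi,\eta_N\ra|$ if $\ell=\ell_N$ and $0$ is interior to $\Phi(N)$. It is the minimum of $\ell$ on $\Delta_C(\xi)$ whenever $\ell$ is defined near $C$. These formulas extend $m=(m_\ell)$ to a continuous homogeneous function on the plane.

Let $\xi_1,\dots,\xi_J$ be rational vectors which span the plane, are permuted by negation, and include the directions of all the walls $N$. Every weight $\chi_a$ is parallel to one of them. In a sector between consecutive $\xi_j$ the vertices of $\Delta_C(\xi)$ depend linearly on $\xi$, so $m_\ell$ is concave there. It is also convex, so it is linear on each sector. Put $q_j=(\xi_j,m(\xi_j))$.

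The next lemma provides one orbifold which desingularizes all the reductions near $0$.

\begin{lemma}\label{l:cone}
One can choose $\cL$ and a vector $w=(0,\delta^0)$, with $\delta^0>0$, so that all sufficiently small elements of the convex cone
$$\cK=\Big\{\tau w+\sum c_jq_j:\ \tau>0,\ c_j\ge0\Big\}$$
are regular.
\end{lemma}

\begin{proof}
Put $q=\sum q_j=(0,\delta^*)$. We first choose $\cL$ so that, for each $C$,
\begin{equation}\label{eq:minkowski}
\Delta_C(q)=\Delta_C(\xi_1)+\dots+\Delta_C(\xi_J).
\end{equation}
The right side is always contained in the left. Inside the subspace $\sum y_a\chi_a=0$, it is defined by finitely many inequalities
\begin{equation}\label{eq:facet}
\lambda\ge\sum_j\min_{\Delta_C(\xi_j)}\lambda,
\end{equation}
where $\lambda=\sum\lambda_ay_a$ is rational and nonnegative on $\Delta_C(0)$. Adding a component of $\sum y_a\chi_a$ to $\lambda$ does not change \eqref{eq:facet}. So by Farkas' lemma we may assume that all $\lambda_a\ge0$. If $\lambda$ is positive on $\Delta_C(0)\setminus\{0\}$, we may assume that all $\lambda_a>0$, and we put $\lambda$ into $\cL$. We also put $\sum y_a$ into $\cL$.

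Otherwise $\lambda$ vanishes at a nonzero point of $\Delta_C(0)$. The weights in the support of this point have $\lambda_a=0$, and they span the plane or a line positively. In the first case all the minima in \eqref{eq:facet} vanish, and \eqref{eq:facet} follows from $y\ge0$.

In the second case the line is the direction of a wall $N\supset C$, and $0$ is interior to $\Phi(N)$. Let $\lambda_\pm$ be the least value of $\lambda_a/|\la\chi_a,\eta_N\ra|$ among the $a$ with $\pm\la\chi_a,\eta_N\ra>0$. Then
$$\lambda\ge\lambda_+y_++\lambda_-y_-,\qquad \min_{\Delta_C(\xi)}\lambda=\lambda_+\la\xi,\eta_N\ra_++\lambda_-\la\xi,\eta_N\ra_- .$$
On $\Delta_C(q)$ we have $y_\pm=\ell_N/2\ge\sum_j\la\xi_j,\eta_N\ra_\pm$, and \eqref{eq:facet} follows again. This proves \eqref{eq:minkowski}.

Call $\Delta_C(\xi,\delta)$ \emph{simple} if the defining inequalities which are equalities at any one point are independent on $\{\sum y_a\chi_a=\xi\}$. We have $\delta^*>0$. When $\delta>0$, the cuts remove every point of $\Delta_C(0)$ whose support does not span the plane. So we can choose $\delta^0>0$, as close to $\delta^*$ as we wish, such that every $\Delta_C(w)$ is simple.

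Take a vertex of $\Delta_C(w)$. The equalities which define it determine a point $v(\xi,\delta)$, which is linear in $(\xi,\delta)$. There are finitely many possible systems of equalities. So $v(q)\in\Delta_C(q)$ if $w$ is close enough to $q$. By \eqref{eq:minkowski}, we have $v(q)=\sum v_j$ with $v_j\in\Delta_C(\xi_j)=\Delta_C(q_j)$. An inequality which is an equality for the sum is an equality for each term. Hence $v(q_j)=v_j\in\Delta_C(q_j)$.

It follows that for $(\xi,\delta)\in\cK$ the point $v(\xi,\delta)$ satisfies all the remaining inequalities strictly. These points are all the vertices of $\Delta_C(\xi,\delta)$, because their normal cones already cover the dual of the recession cone $\Delta_C(0)$. So $\Delta_C(\xi,\delta)$ is simple, which is regularity near $C$.

Along a wall, away from the $C$, regularity follows from the inequality $\delta_{\ell_N}>|\la\xi,\eta_N\ra|$, which holds on $\cK$. Away from the walls, $\Phi$ is a submersion.
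\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:two}]
Let $Z$ be the closure of the set of almost regular values which are not good, and suppose that $Z\ne\emptyset$. Take a point of $Z$ of largest Euclidean norm and translate it to $0$. Then some closed half-plane with $0$ on its boundary meets $Z$ only at $0$. We show that all almost regular values near $0$ are good, which is a contradiction.

Suppose that $0$ lies on an edge of $\Phi(M)$. The preimage of the edge is a wall $N$, and $\ell_N=|\la\xi,\eta_N\ra|$ on the whole level $\Phi^{-1}(\xi)$ for small $\xi$. So each regular $X(\xi,\delta)$ equals its own part $\{\ell_N\le c\}$, for some $c<\eps$. It is HR by Lemma~\ref{l:monotone}(a).

Suppose now that $0$ is interior. Choose $\cL$ and $w$ by Lemma~\ref{l:cone}, and then choose $\eps$ small enough for Lemmas~\ref{l:monotone} and~\ref{l:cone}. Let $\Gamma$ be a closed semicircle about $0$ in the above half-plane. We take it so small that $|\xi|<\eps$ and $m(\xi)<\eps$ on $\Gamma$, and that its points are almost regular. They are then good.

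Fix $\xi\in\Gamma$. We claim that some $X(\xi,\delta')$ with $m(\xi)<\delta'<\eps$ is regular and HR. Start with an HR desingularization of the reduction at $\xi$, and treat the $\ell\in\cL$ in turn. If the minimum of $\ell$ on the current space exceeds $m_\ell(\xi)$, we can arrange $\delta'_\ell>m_\ell(\xi)$ without changing the space. Otherwise we cut slightly above the minimum. This preserves HR by Lemmas~\ref{l:monotone}(a) and~\ref{l:blowup}, and the claim follows.

Since $m$ is linear on each sector, the point
$$z(\xi,\tau)=(\xi,m(\xi))+\tau w$$
lies in $\cK$ for $\tau>0$. By the claim and Lemma~\ref{l:monotone}(b), the space $X(z(\xi,\tau))$ is HR for small $\tau$. If it is HR for one pair $(\xi,\tau)$, then it is HR for nearby $\xi$ by openness, and for all smaller $\tau$ by Lemma~\ref{l:monotone}(b). As $\Gamma$ is compact, one small $\tau$ works for all $\xi\in\Gamma$.

Over the small elements of $\cK$ the spaces $X(\xi,\delta)$ form a trivial family, with an affine symplectic class. We have just found a path of HR classes in this family. The ends of $\Gamma$ are opposite, so the midpoint of the ends of the path has the form $(0,\delta)$ with $0<\delta<\eps$. By Lemma~\ref{l:convex}, $X(0,\delta)$ is HR. Hence $X(\xi,\delta)$ is regular and HR for all $\xi$ near $0$. Since $\delta>0$, Lemma~\ref{l:monotone}(b) shows that every almost regular $\xi$ near $0$ is good.
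\end{proof}

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{th:skeleton}]
We first show, by induction on the rank, that every stratum of positive rank is good. It is enough to treat $M$ itself, with rank $r=\dim T\ge2$.

Let $\xi$ be almost regular. Choose a generic affine plane $\Pi$ through $\xi$ with rational direction. It misses the images of the strata of rank at most $r-3$, and it is transverse to the images of the other strata. The subtorus $T'$ which annihilates its direction acts locally freely on $\Phi^{-1}(\Pi)$. So $M'=\Phi^{-1}(\Pi)/T'$ is a connected Hamiltonian orbifold of rank two.

The fixed components of $M'$ are reductions of strata of rank $r-2$ at regular values, so they are HR. The walls of $M'$ come from walls $N$ of $M$. Their interior values are almost regular values of $N$, so they are good, by reduction in stages. Theorem~\ref{th:two} shows that $\xi$ is good for $M'$, and hence for $M$. In particular, the reductions of $M$ by $T$ at regular values are HR.

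Now let $S\subset T$ be any subtorus, and put $G=T\times S^1$. Let $P$ be a projective space on which $G/S$ acts torically. Choose its moment simplex so that the $S^1$-coordinate is nonconstant on each edge, and so that it contains a large ball about $0$. No weight of $P$ is then proportional to a weight of $M$. So the strata of rank one of $M\times P$ are copies of those of $M$, together with products of a fixed component and a sphere. Thus $M\times P$ satisfies the hypotheses of the theorem.

Let $\xi\in\t^*$ restrict to a regular value for $S$. If the ball is large enough, the level $(\xi,0)$ of $M\times P$ involves only the free part of $P$. This value is then regular, and the reduction by $G$ is the reduction of $M$ by $S$. It is HR by the first part.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
A stratum $N$ of rank one contains a fixed point, and its weights there are proportional. So $\dim N\le6$, and its reductions have dimension at most four. In dimension at most two the HR condition is automatic. In dimension four it says that $b^+=1$.

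Let $\dim N=6$. Near the minimum, the reduced space is a weighted projective plane, which has $b^+=1$. Let $0$ be an interior critical value. The reductions at levels $|t|<\delta$, cut at $\ell\ge\delta$ around the fixed points of level $0$, form a trivial family. For $\delta$ slightly larger than $|t|>0$, this space is a small cut of the reduction at $t$ along points and curves. By the decomposition in the proof of Lemma~\ref{l:blowup}, such a cut does not change $b^+$. So $b^+$ is the same on the two sides of $0$ and on the desingularization. Hence $N$ is good, and Theorem~\ref{th:skeleton} applies.

The odd cohomology of the regular reductions vanishes by Theorem~\ref{th:kirwan}, which gives the last assertion.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
(a) Let $\dim M=2n$. The $n$ weights at a fixed point span a space of dimension at least $n-2$, so no four of them are proportional.

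(b) Let $K$ be the group and $\Psi$ its moment map. Let $N$ be a component of $M^S$, for a subtorus $S\subset T$, and let $L$ be the centralizer of $S$ in $K$. For $\nu\in\Psi(N)$, the fibre $\Psi^{-1}(\nu)$ is one orbit of $K_\nu$. Its $S$-fixed set is therefore a finite union of orbits of $K_\nu\cap L$. So $\Psi$ maps $N/L$, with finite fibres, into a set of dimension at most $\dim T/S$. This gives
$$\dim N\le\dim L/S+\dim T/S.$$
The bound is $0$ for $S=T$, and at most $4$ when $S$ has codimension one. Thus Theorem~\ref{th:main} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:index}]
Let $\dim M=2n$ and $h_i=b_{2i}(M)$. Write $2i(p)$ for the index of a fixed point $p$, and $e(p)$ for the product of its weights, which has sign $(-1)^{i(p)}$. Setting the equivariant parameter equal to $1$ identifies $H^{2k}_{S^1}(M)$ with a space $V_k$ of functions on the fixed set. The triangular basis given by Morse theory has one element of degree $2i(p)$ for each $p$. Hence $\dim V_k=h_0+\dots+h_k$.

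Choose numbers $c_j$ which separate the values of $\Phi$ at the fixed points with $i(p)\le j$ from those with $i(p)>j$. Let $k\le n/2$, and let $u\in V_k$ have image $\bar u\in H^{2k}(M)$. The localization formula gives
$$Q_k(\bar u):=\int_M\bar u^2\omega^{n-2k}=\sum_p\frac{u(p)^2}{e(p)}\prod_{j=k}^{n-k-1}\big(c_j-\Phi(p)\big).$$
The coefficient of $u(p)^2$ is nonzero. Its sign is $(-1)^k$ unless $i(p)$ or $n-i(p)$ is one of $k-1,k-3,\dots$. Require $u$ to vanish at these $2(h_{k-1}+h_{k-3}+\cdots)$ points. We obtain a subspace of $H^{2k}(M)$ on which $(-1)^kQ_k$ is positive definite, of dimension at least
$$a_k=h_k-h_{k-1}+h_{k-2}-\cdots.$$

Since $Q_k(\omega\alpha)=Q_{k-1}(\alpha)$, there is also a negative definite subspace of dimension at least $a_{k-1}$. But $a_k+a_{k-1}=h_k$. So $(-1)^kQ_k$ is nondegenerate, and it has a maximal negative definite subspace inside $\omega H^{2k-2}(M)$. As $Q_{k-1}$ is nondegenerate too, $(-1)^kQ_k$ is positive definite on the orthogonal complement of $\omega H^{2k-2}(M)$. This complement is the kernel of $\omega^{n-2k+1}$.
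\end{proof}

\noindent{\bf Remark.} The proof of Theorem~\ref{th:two} joins two opposite values by a path of good values which goes around the value in question. On a line there is no such path. This is why the strata of rank one appear as a hypothesis in Theorem~\ref{th:skeleton}.

\end{document}
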